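\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\mathrm{e}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title[Dimerization of strongly interacting Peierls chains]{Dimerization of strongly interacting Peierls chains and the Cross--Fisher law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Peierls chains with interacting electrons. We prove that alternating the couplings of the spin-$\frac12$ Heisenberg chain by $\delta$ lowers its energy per site by $\delta^{4/3+o(1)}$, as predicted by Cross and Fisher. The spin-Peierls chain is therefore dimerized for every rigidity $\mu$. Its distortion is $\mu^{-3/2+o(1)}$, and disappears at temperature $\mu^{-1+o(1)}$. We also prove that, for every rigidity, the half-filled Peierls--Hubbard model of polyacetylene is dimerized for all large repulsions $U$, with distortion $U^{-3/2+o(1)}$.
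\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article establishes the Peierls instability for chains of strongly interacting electrons. In the Su--Schrieffer--Heeger (SSH) model of polyacetylene, a chain is described by its hopping amplitudes $\bt=(t_n)$. Its energy is the sum of an elastic term, of rigidity $\mu$, and of the ground state energy of free electrons. By a theorem of Kennedy and Lieb~\cite{KL}, the minimizers on an even ring have the form
\begin{equation}\label{eq:dimer}
t_n=W\pm(-1)^n\delta .
\end{equation}
An explicit computation shows that the electrons gain an energy of order $\delta^2|\log\delta|$ from this alternation. So $\delta>0$ for long chains, however large $\mu$ is. This dimerization is the starting point of the work of Gontier, Kouande and S\'er\'e on the critical temperature~\cite{GKS1}, and on the exponential localization of the kinks which connect the two dimerized states~\cite{GKS2}.

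The standard way to include the repulsion between electrons is to add a Hubbard term of strength $U$. Lieb and Nachtergaele~\cite{LN} proved that the minimum is still attained at a configuration~\eqref{eq:dimer} when the length of the ring is $2$ modulo $4$. Their theorem does not decide whether $\delta>0$. Perturbation theory answers this question only when $U$ is small, depending on $\mu$.

For large $U$ the band picture breaks down, and the electrons behave like an antiferromagnetic Heisenberg chain. In 1979, Cross and Fisher~\cite{CF} predicted by bosonization that this chain gains an energy $\delta^{4/3}$ from the alternation. Since $4/3<2$, it should dimerize for every rigidity, below a temperature of order $1/\mu$. This is the \emph{spin-Peierls transition}.

\medskip

We prove these predictions at the level of exponents (Theorems~\ref{th:CF} and~\ref{th:SP}). To our knowledge, it was not known that the energy gain is even large compared with $\delta^2$. We then show that strong repulsion does not destroy the dimerization of the Peierls--Hubbard chain, at any fixed rigidity (Theorem~\ref{th:Hubbard}). This needs a separate argument, because the energy gained is only $U^{-3+o(1)}$, while replacing the Hubbard chain by the Heisenberg chain makes an error of order $U^{-3}$.

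\medskip

Let us describe the closest earlier work. Aizenman and Nachtergaele~\cite{AN} represented the Heisenberg chain as a random-cluster model on $\Z\times\R$. This identified the Cross--Fisher exponent with a thermal exponent of a four-state Potts model, whose value was conjectural (see also~\cite{BE}). Crossing estimates on $\Z\times\R$ are due to Duminil-Copin, Li and Manolescu~\cite{DLM}. On the lattice $\Z^2$, the Potts exponents were recently obtained by Chen, Duminil-Copin, He, Jacopin, Krachun, Manolescu and Xia~\cite{Chen}, from the free field limit of~\cite{DKLM} and the scaling relations of~\cite{DM}. One of their estimates, recalled in Theorem~\ref{th:input}, is an essential input here.

The lattice and continuous-time models have commuting transfer matrices at $\delta=0$, a classical fact recently used for the XXZ chain in~\cite{Ryan}. This gives no information for $\delta\neq0$, nor on correlations at different times. Our contribution is to show that two equal-time estimates at $\delta=0$ are enough to determine the energy gain, and to carry the result over to the Hubbard chain.

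\medskip

We do not treat intermediate values of $U$. Nor do we obtain the logarithmic corrections predicted in~\cite{BE}, or the exponent of the spin gap.

\section{Peierls chains with interactions, and main results}

We write $E_0(H)$ for the lowest eigenvalue of $H$. The positive constants $c,C$ may change from line to line, and may depend on the small parameter $\eta$.

\subsection{The Peierls--Hubbard model}

Consider spin-$\frac12$ fermions on $\Z/L\Z$, and let $q_n:=\sum_\sigma c^*_{n\sigma}c_{n\sigma}-1$ be the charge at site $n$. For $\bt\in[0,\infty)^L$ we set, on Fock space,
\[
H^{\rm Hub}(\bt):=-\sum_{n,\sigma}t_n\left(c^*_{n+1,\sigma}c_{n\sigma}+c^*_{n\sigma}c_{n+1,\sigma}\right)+\frac U2\sum_nq_n^2 .
\]
The chemical potential included here is that of half filling. The Peierls--Hubbard energy is
\[
\boxed{\cE^{(L)}(\bt):=\frac\mu2\sum_n(t_n-1)^2+E_0\big(H^{\rm Hub}(\bt)\big)}\ .
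\]
For $U=0$ it is the SSH energy of~\cite{KL,GKS2}.

\begin{theorem}\label{th:Hubbard}
There is $\alpha>0$ with the following property. For all $\mu_0,\eta>0$, there is $U_0$ such that, if $U\ge U_0$ and $\mu_0\le\mu\le U^\alpha$, then for all large enough $L\equiv2\bmod4$, every minimizer $\bt$ of $\cE^{(L)}$ satisfies
\[
\forall n,\qquad(\mu U)^{-3/2-\eta}\le|t_{n+1}-t_n|\le(\mu U)^{-3/2+\eta}.
\]
\end{theorem}

In particular, the minimizers~\eqref{eq:dimer} of Lieb and Nachtergaele have a distortion which stays positive as $L\to\infty$.

\subsection{The spin-Peierls model}

Let $P_n:=\frac14-\bS_n\cdot\bS_{n+1}$ be the singlet projector of two neighbouring spins $\frac12$. For $N$ even and $|\delta|\le1$, we define
\[
H_N(\delta):=-\sum_{n=0}^{N-2}\big(1+(-1)^n\delta\big)P_n,\qquad
f_\beta(\delta):=-\lim_{N\to\infty}\frac1{N\beta}\log\Tr\re^{-\beta H_N(\delta)} .
\]
As $\beta\to\infty$, $f_\beta$ converges uniformly to the ground state energy per site $f_\infty$. We set $e_0:=f_\infty(0)<0$. The energy gained by alternation is
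\[
G_\beta(\delta):=f_\beta(0)-f_\beta(\delta).
\]
This function is even and convex, and $0\le G_\beta(\delta)\le|\delta|$.

\begin{theorem}\label{th:CF}
For every $\eta>0$ there are $c,C>0$ such that, for all $4\le\beta\le\infty$ and $0<\delta\le\frac12$,
\begin{align}
G_\beta(\delta)&\le C\delta^2\min\{\beta,\delta^{-2/3}\}^{1+\eta},\label{eq:upper}\\
G_\beta(\delta)&\ge c\,\delta^{4/3+\eta}\qquad\text{if }\beta\ge C\delta^{-2/3-\eta}.\label{eq:lower}
\end{align}
In particular, $G_\infty(\delta)=\delta^{4/3+o(1)}$ as $\delta\to0^+$.
\end{theorem}

By convexity, the one-sided derivatives of $G_\infty$, which measure the dimer order in the ground state, are $\delta^{1/3+o(1)}$.

We now let the couplings relax. The minimum of the energy is attained at a two-periodic configuration~\cite[Theorem 4]{LN}, so we consider couplings $W+(-1)^n\delta$ with $0\le\delta\le W$. Their free energy per site at temperature $\theta\ge0$ is
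\[
F_\theta(W,\delta):=\frac\mu2\left((W-1)^2+\delta^2\right)+Wf_{W/\theta}(\delta/W),
\]
extended by continuity to $W=0$.

\begin{theorem}\label{th:SP}
For every $\mu>0$, all minimizers of $F_0$ have $\delta>0$. In addition, for every $\eta>0$ and all large enough $\mu$, the minimizers of $F_\theta$ satisfy
\[
\mu^{-3/2-\eta}\le\delta\le\mu^{-3/2+\eta}\quad\text{if }0\le\theta\le\mu^{-1-\eta},
\qquad\text{and}\qquad
\delta=0\quad\text{if }\mu^{-1+\eta}\le\theta\le\tfrac18 .
\]
\end{theorem}

For free electrons, the critical temperature is instead exponentially small in $\mu$, see~\cite{GKS1}.

\subsection{The loop representation}\label{ssec:loops}

We recall the representation of~\cite{AN}. Draw a vertical time line through each site. A \emph{bar} at $z=(n,\tau)$ joins the lines $n$ and $n+1$ at time $\tau$, and is called even or odd according to $n$. A configuration $\omega$ of bars defines loops: one follows a line, crosses each bar that one meets, and then reverses direction. On the cylinder $\{0,\dots,N-2\}\times\R/\beta\Z$, we have
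\begin{equation}\label{eq:loops}
\Tr\re^{-\beta H_N(\delta)}=\int2^{\#\text{loops}(\omega)}\prod_{(n,\tau)\in\omega}\frac{1+(-1)^n\delta}{2}\,d\omega ,
\end{equation}
where $d\omega=\sum_k\frac1{k!}dz_1\cdots dz_k$ and $\int dz=\sum_n\int d\tau$. Let $\nu$ be the corresponding probability measure for $\delta=0$.

The region between the lines $n$ and $n+1$ is the $n$-th column. Odd columns are called primal, and even columns dual. A bar at $(n,\tau)$ cuts column $n$ and links the columns $n\pm1$. The loops are the interfaces between primal and dual clusters, and $\nu$ is the self-dual continuous-time random-cluster measure with cluster weight $4$. A configuration increases when an even bar is added or an odd bar is removed.

A \emph{box} is a product of an interval of bonds and an interval of time. An \emph{$\ell$-box} has $\ell$ bonds and a height in $[\ell,2\ell]$, where $\ell\ge2$ is always a power of $2$. We use the following known facts.

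\begin{enumerate}
\item[(a)] \emph{Monotonicity} (\cite{AN,Bj}). The measures satisfy the FKG inequality. Given the bars outside a box $B$, the law in $B$ is a measure $\phi_B^\xi$ which depends only on the primal connections $\xi$ made outside $B$. It increases with $\xi$, from the free measure $\phi_B^0$ to the wired measure $\phi_B^1$.
\item[(b)] \emph{Crossing estimates} (\cite[Theorem 1.5 and Section 5]{DLM}). There is a unique infinite volume measure $\phi$. Large rectangles of a given aspect ratio are crossed in either direction, by a primal path or by a dual path, each with probability at least $c$. This holds uniformly in boundary conditions imposed at a distance proportional to their size.
\end{enumerate}

For an $\ell$-box $B$, let $B'$ be the concentric box of half the size. Let $A_B$ (resp. $A_B^*$) be the event that a primal (resp. dual) circuit in $B$ surrounds the $2$-neighbourhood of $B'$. For $\ell$ large, both events have $\phi_B^\xi$-probability at least $c$. Conditioning on the outermost circuit gives, as usual,
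\begin{equation}\label{eq:circuit}
\phi_B^\xi[F\mid A_B]\ge\phi_B^1[F],\qquad\phi_B^\xi[F\mid A_B^*]\le\phi_B^0[F],
\end{equation}
for every increasing function $F$ of the bars in $B'$ and of the connections between points of $B'$ and its adjacent columns.

\medskip

Let $\chi(n,\tau)$ be the indicator that the lines $n$ and $n+1$ belong to the same loop at time $\tau$. Equivalently, the columns $n\pm1$ belong to the same cluster at that time, boundary conditions included. The shift by one site exchanges primal and dual, and preserves $\phi$. So $m:=\phi[\chi(z)]$ does not depend on $z$, and
\[
\eps(n,\tau):=(-1)^n\big(\chi(n,\tau)-m\big)
\]
is an increasing function with $\phi[\eps(z)]=0$. Let $z\in B$ be at distance $d$ from $\partial B$. The argument leading to~\eqref{eq:circuit}, with (b) applied in dyadic annuli, gives
\begin{equation}\label{eq:mixing}
\phi_B^1[\eps(z)]-\phi_B^0[\eps(z)]\le\phi_B^1[\text{no dual circuit surrounds the $2$-neighbourhood of }z]\le Cd^{-c}.
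\end{equation}

Adding a bar at $z$ creates a loop if $\chi(z)=1$, and removes one otherwise. The conditional intensity of the bars is therefore $\frac14(1+3\chi(z))\le1$. Let $M_+(D)$ and $M_-(D)$ count the even and odd bars in a region $D$, and set $M:=M_+-M_-$. If $D$ has as many even as odd bonds, then for any boundary condition,
\begin{equation}\label{eq:mean}
\E[M(D)]=\frac34\int_D\E[\eps(z)]\,dz .
\end{equation}

\subsection{Strategy of the proof}

We state three results, whose proofs are postponed to Sections~\ref{sec:influence} and~\ref{sec:lemmas}, and deduce the theorems from them. The first one measures the dimerization induced by a boundary.

\begin{proposition}\label{prop:influence}
Let $\eta>0$.
\begin{enumerate}
\item[(i)] If $z\in B$ is at distance $d$ from $\partial B$, then $|\phi_B^\xi[\eps(z)]|\le C(1+d)^{-1/2+\eta}$ for all $\xi$.
\item[(ii)] If $B$ is an $\ell$-box and $z\in B$ lies on an even bond, then $\phi_B^1[\eps(z)]\ge c\,\ell^{-1/2-\eta}$.
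\end{enumerate}
\end{proposition}

The second one turns this bound on expectations into a bound on exponential moments. An \emph{$\ell$-slab} is the product of $\ell$ consecutive bonds with the whole time circle.

\begin{lemma}\label{lem:moments}
For every $\eta>0$ there is $C$ such that the following holds, with $\sigma(\ell):=C\ell^{3/2+\eta}$, for all $|s|\le1/\sigma(\ell)$.
\begin{enumerate}
\item[(i)] For every $\ell$-box $B$ and every $\xi$, we have $\log\phi_B^\xi[\re^{sM(B)}]\le2$.
\item[(ii)] Assume $2\ell\le\beta<4\ell$. If $D$ is a union of $K$ consecutive $\ell$-slabs, at distance at least $\beta$ from the ends of the cylinder, then
\[
\log\nu[\re^{sM(D)}]\le s\,\nu[M(D)]+K\sigma(\ell)^2s^2 .
\]
\end{enumerate}
\end{lemma}

The last one compares the Hubbard and Heisenberg chains beyond the order $U^{-3}$. Let $e_U(W,\delta)$ be the limit of $L^{-1}E_0(H^{\rm Hub}(\bt))$ for $t_n=W+(-1)^n\delta$.

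\begin{lemma}\label{lem:expansion}
There are $v\in\R$ and $\kappa,C>0$ such that, for $U$ large, $\frac12\le W\le\frac32$ and $0\le\delta\le\frac14$,
\[
\left|e_U(W,\delta)-\frac4U(W^2+\delta^2)f_\infty(\rho)-\frac{vW^4}{U^3}\right|\le\frac C{U^3}\left(\delta+\frac1U\right)^\kappa,
\qquad\rho:=\frac{2W\delta}{W^2+\delta^2}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:CF}]
We may assume that $\beta$ is finite, since the constants do not depend on it. We may also assume that $\eta$ and $\delta$ are small, since $G_\beta$ is non-decreasing and bounded.

Fix $\ell\le\beta/2$. Let $D$ be a union of consecutive $\ell$-slabs whose distances to both ends of the cylinder lie in $[\beta,2\beta]$, and tile $D$ by $\ell$-boxes. There are at most $N\beta/\ell^2$ boxes. Setting the couplings outside $D$ equal to $1$ does not change the free energy per site. So~\eqref{eq:loops} gives
\[
G_\beta(\delta)=G_\beta(\pm\delta)=\lim_{N\to\infty}\frac1{N\beta}\log\nu[\re^{X_\pm}],\qquad X_\pm:=aM_\pm-bM_\mp ,
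\]
where $M_\pm=M_\pm(D)$, $a:=\log(1+\delta)$ and $b:=-\log(1-\delta)$. Note that $0\le b-a\le2\delta^2$.

\medskip

\emph{Upper bound.} We have $X_\pm\le\pm sM$ with $s:=(a+b)/2\le2\delta$. Choose the largest $\ell\le\beta/2$ such that $s\sigma(\ell)\le1$.

If $\beta<4\ell$, we apply Lemma~\ref{lem:moments}(ii) with $s$ and with $-s$, and add the results. The linear terms cancel, and we get $G_\beta(\delta)\le s^2\sigma(\ell)^2/\ell^2$. Otherwise $s\sigma(2\ell)>1$. We then apply Lemma~\ref{lem:moments}(i) to one box after the other, and get $G_\beta(\delta)\le2/\ell^2\le Cs^2\sigma(\ell)^2/\ell^2$.

In both cases $G_\beta(\delta)\le C\delta^2\ell^{1+2\eta}$, with $\ell\le C\min\{\beta,\delta^{-2/3}\}$. As $\eta$ is arbitrary, this proves~\eqref{eq:upper}.

\medskip

\emph{Lower bound.} Take $\ell$ large, and set $A:=\bigcap_BA_B$ and $A^*:=\bigcap_BA_B^*$. Both events have probability at least $\exp(-CN\beta/\ell^2)$. By Jensen's inequality,
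\[
\log\nu[\re^{X_+}]+\log\nu[\re^{X_-}]\ge-CN\beta\ell^{-2}+\nu[X_+\mid A]+\nu[X_-\mid A^*].
\]
The FKG inequality gives $\nu[M_-\mid A]\le\nu[M_-]\le\nu[M_-\mid A^*]$, and the reverse inequalities for the number of even bars in any region. Hence
\[
\nu[X_+\mid A]+\nu[X_-\mid A^*]\ge a\big(\nu[M_+\mid A]-\nu[M_+\mid A^*]\big)-(b-a)\,\nu[M_++M_-].
\]
The subtracted term is at most $2\delta^2N\beta$. In the first term, we may keep only the bars in the inner boxes $B'$. By~\eqref{eq:circuit}, Proposition~\ref{prop:influence}(ii) and $\phi_B^0[\eps]\le0$, each box contributes to the bracket at least
\[
\phi_B^1[M_+(B')]-\phi_B^0[M_+(B')]\ge c\,\ell^{3/2-\eta}.
\]
We obtain
\[
G_\beta(\delta)\ge\ell^{-2}\big(c\,\delta\ell^{3/2-\eta}-C\big)-\delta^2 .
\]
Choose the smallest $\ell$ for which the bracket exceeds $1$. It is of order $\delta^{-2/(3-2\eta)}$, so that $\ell^{-2}\gg\delta^2$, and it is admissible if $\beta\ge2\ell$. This proves~\eqref{eq:lower}.
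\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:SP}]
Minimizers exist, as $F_\theta$ is continuous and coercive. The minimum of $F_0(\cdot,0)$ is attained at $W=1-e_0/\mu>0$. By~\eqref{eq:lower},
\[
F_0(W,\delta)-F_0(W,0)=\frac\mu2\delta^2-WG_\infty(\delta/W)
\]
is negative for small $\delta>0$. This proves the first claim.

Now let $\lambda:=1/\mu$ be small, and let $(W,\delta)$ minimize $F_\theta$. The magnetic term is $1$-Lipschitz in each of $W$ and $\delta$, so comparison with $(1,0)$ gives $|W-1|+\delta\le C\lambda$. Set $g(x):=2WG_{W/\theta}(x/W)$. Then $\delta$ minimizes $x^2-\lambda g(x)$ on $[0,W/2]$. If $\mu^{-1+\eta}\le\theta\le\frac18$, the bound~\eqref{eq:upper} gives $\lambda g(x)\le x^2/2$, hence $\delta=0$.

If $\theta\le\mu^{-1-\eta}$, we compare with $x=\lambda^{3/2+\gamma}$, where $\gamma>0$ is small. The bound~\eqref{eq:lower} applies, and gives $\lambda g(x)\ge\lambda^{3+4\gamma/3+o(1)}$, whereas $x^2=\lambda^{3+2\gamma}$. For small $\lambda$, we deduce
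\begin{equation}\label{eq:optim}
\delta^2+\lambda^{3+2\gamma}\le\lambda g(\delta)\le C_\gamma\,\lambda\,\delta^{4/3-\gamma},
\end{equation}
where we used~\eqref{eq:upper} in the last step. The first term on the left bounds $\delta$ from above, and the second one bounds it from below. As $\gamma$ is arbitrary, we get $\delta=\lambda^{3/2+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Hubbard}]
We first consider a minimizer $(W,\delta)$, with $0\le\delta\le W$, of
\[
F(W,\delta):=\frac\mu2\left((W-1)^2+\delta^2\right)+e_U(W,\delta).
\]
Set $\lambda:=1/(\mu U)$. A trial state with one electron per site shows that $e_U\le0$. Next, add $\frac U4(q_n^2+q_{n+1}^2)$ to the hopping term of the bond $n$. With one or three electrons, this operator is at least $U/4-t_n\ge-t_n^2/U$. Its only other negative eigenvalue is that of $\left(\begin{smallmatrix}0&-2t_n\\-2t_n&U/2\end{smallmatrix}\right)$, which is at least $-8t_n^2/U$. So $e_U\ge-8(W^2+\delta^2)/U$, and $F(W,\delta)\le F(1,0)\le0$ implies
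\[
(W-1)^2+\delta^2\le C\lambda .
\]

For $0\le x\le C\lambda^{1/2}$, Lemma~\ref{lem:expansion} gives
\[
\frac2\mu F(W,x)=\text{const}+(1+8\lambda e_0)\big(x^2-\lambda g(x)\big)+O\big(\lambda U^{-2-\kappa/2}\big),
\]
where the constant does not depend on $x$, and
\[
g(x):=\frac{8(W^2+x^2)}{1+8\lambda e_0}\,G_\infty\left(\frac{2Wx}{W^2+x^2}\right).
\]
Take $\alpha:=\kappa/8$. Then $U^{-1}\le\lambda^{1/(1+\alpha)}$, and the error term is $O(\lambda^{3+\gamma_0})$ for some $\gamma_0>0$. So~\eqref{eq:optim} holds again when $2\gamma<\gamma_0$, and $\delta=\lambda^{3/2+o(1)}$.

\medskip

On two-periodic configurations, $L^{-1}\cE^{(L)}$ is coercive uniformly in $L$, and converges to $F$ locally uniformly. The claimed bounds therefore hold for the two-periodic minimizers when $L$ is large.

Finally, cut the ring through two opposite bonds. Let $\bt'$ and $\bt''$ be obtained from $\bt$ by keeping one of the two halves and reflecting it. For $L\equiv2\bmod4$, we have $\cE^{(L)}(\bt')+\cE^{(L)}(\bt'')\le2\cE^{(L)}(\bt)$ by~\cite[Lemma 7]{LN}. So reflections of minimizers are minimizers. Suppose that a minimizer alternates between two values on $k\ge2$ consecutive bonds. Reflecting through the last of them gives a minimizer which alternates on $2k-1$ bonds, or on the whole ring. Starting from any pair $(t_n,t_{n+1})$ of a minimizer, we see that its two-periodic extension is a minimizer. This concludes the proof.
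\end{proof}

\section{Dimerization induced by a boundary}\label{sec:influence}

This section contains the proof of Proposition~\ref{prop:influence}. We begin with an elementary tool, which is also needed in Section~\ref{sec:lemmas}.

For a centered random variable $Z$, let $\|Z\|_*$ be the infimum of the $\sigma>0$ such that $\log\E\re^{sZ}\le\sigma^2s^2$ for all $|s|\le1/\sigma$. H\"older's inequality gives the triangle inequality for $\|\cdot\|_*$, and Hoeffding's lemma gives $\|Z\|_*\le\|Z\|_\infty$. Moreover $\Var Z\le2\|Z\|_*^2$. A sum of $k$ martingale increments, each of conditional norm at most $\sigma$, has norm at most $\sqrt k\,\sigma$.

The next lemma holds both in continuous time and on the lattice.

\begin{lemma}\label{lem:recursion}
Let $B_1,\dots,B_k$ be disjoint boxes, and let $Y_i$ be a function of the configuration in $B_i$. Assume that there are numbers $y_i$ such that, for every boundary condition on $B_i$,
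\[
\|Y_i-\E Y_i\|_*\le\sigma\qquad\text{and}\qquad|\E Y_i-y_i|\le w .
\]
Then $Y:=\sum_iY_i$ satisfies $\|Y-\E Y\|_*\le\sqrt k\,\sigma+4kw$ in any domain containing the boxes, under any conditioning outside them.
\end{lemma}

\begin{proof}
Let $\cF_i$ be generated by the configuration outside $B_i\cup\dots\cup B_k$, and let $m_i$ be the conditional mean of $Y_i$ given the configuration outside $B_i$. The variables
\[
Y_i-\E[Y_i\mid\cF_i]=(Y_i-m_i)+(m_i-\E[m_i\mid\cF_i])
\]
are martingale increments of conditional norm at most $\sigma+2w$. The remainder $\sum_i\E[Y_i\mid\cF_i]-\E Y$ is centered and bounded by $2kw$.
\end{proof}

\subsection{Comparison with the square lattice}

Let $\psi$ denote the random-cluster measures on $\Z^2$ with cluster weight $4$ and critical edge weight $p=2/3$. We write $\omega_e$ for the indicator that the edge $e$ is open. The facts (a) and (b), hence also~\eqref{eq:circuit} and~\eqref{eq:mixing}, hold for $\psi$, see~\cite{Gr,DST}. By self-duality, $\psi[\omega_e]=\frac12$.

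\begin{theorem}[{\cite[Theorem 1.2]{Chen}}]\label{th:input}
Let $\Lambda_R:=[-R,R]^2$, and let $e$ be an edge incident to the origin. Then
\[
\Delta(R):=\psi^1_{\Lambda_R}[\omega_e]-\psi^0_{\Lambda_R}[\omega_e]=R^{-1/2+o(1)}\qquad\text{as }R\to\infty .
\]
\end{theorem}

By duality and monotonicity, both $\psi^1_{\Lambda_{R+2}}[\omega_e]-\frac12$ and $\frac12-\psi^0_{\Lambda_{R+2}}[\omega_e]$ are at most $\psi^1_{\Lambda_R}[\omega_e]-\frac12$. Hence
\begin{equation}\label{eq:halfDelta}
\psi^1_{\Lambda_R}[\omega_e]-\tfrac12\ge\tfrac12\Delta(R+2).
\end{equation}

We draw the lattice as follows. To the vertical lines through the sites, add horizontal lines at half-integer heights. The face between the vertical lines $n$ and $n+1$ at height $k\in\Z$ is denoted by $(n,k)$, and is primal if $n+k$ is odd. The primal faces, with one edge through each crossing of the lines, form a rotated copy of $\Z^2$. Resolving each crossing into two arcs, which avoid the open primal or dual edge, produces loops. The weight of a configuration is proportional to $2^{\#\text{loops}}$. We define $\chi(n,0)$ and $\eps(n,0)$ as before, so that $\chi(n,0)=1$ if and only if the faces $(n\pm1,0)$ are connected.

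For $N$ even, let $S_N$ be the infinite vertical strip formed by the lines $0,\dots,N-1$. In both models, its wired measure is the limit of finite strips closed at the top and bottom by the pairing $\pi_0:=\{\{0,1\},\{2,3\},\dots\}$. On the lattice, the horizontal lines $2j+\frac12$ and $2j+\frac32$ are in addition joined at both ends.

\begin{lemma}\label{lem:transfer}
The sequence $(\chi(n,0))_n$ has the same law under $\phi^1_{S_N}$ and $\psi^1_{S_N}$. It also has the same law under $\phi$ and $\psi$.
\end{lemma}

\begin{proof}
The commutation relation below is a case of Sklyanin's construction~\cite{Sk}. We give a direct verification.

Let $e_j$ be the Temperley--Lieb diagram of a bar between the lines $j$ and $j+1$, with weight $2$ for closed loops. Thus $e_j^2=2e_j$, $e_je_{j\pm1}e_j=e_j$, and $e_i$ commutes with $e_j$ if $|i-j|\ge2$. Add an auxiliary line $-1$, and set
\[
R_j:=1+e_j,\qquad J:=R_{-1}R_0\cdots R_{N-2},\qquad K:=\sum_{j=0}^{N-2}e_j,\qquad K':=\sum_{j=-1}^{N-3}e_j .
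\]
Let $*$ reverse the order of products, and let ${\rm tr}$ close the line $-1$ on itself. In continuous time, a piece of strip of height $\tau$ acts on non-crossing pairings as $\re^{\tau K/2}$. On the lattice, two consecutive rows act as $\mathcal T:={\rm tr}(JJ^*)$. Indeed, the auxiliary line crosses all the others, turns around, and crosses them back.

The relations give
\[
e_{j+1}R_jR_{j+1}=4e_{j+1}+e_{j+1}e_j,\qquad R_jR_{j+1}e_j=4e_j+e_{j+1}e_j .
\]
Their difference is $4(R_{j+1}-R_j)$. If $J_j$ denotes $J$ with the factor $R_j$ omitted, this yields $e_{j+1}J-Je_j=4(J_j-J_{j+1})$. Summing over $j$, we get $KJ-JK'=4(J_{-1}-J_{N-2})$. Together with the reversed identity, this shows that
\[
[K,JJ^*]=4\big(J_{-1}J^*-JJ_{-1}^*\big)-4\big(J_{N-2}J^*-JJ_{N-2}^*\big).
\]
The second bracket vanishes, since $J=J_{N-2}R_{N-2}$. The first one equals $[J_{-1}J_{-1}^*,R_{-1}]$. Its partial trace vanishes, because $J_{-1}$ does not involve the line $-1$ and ${\rm tr}\,R_{-1}=3$. So $[K,\mathcal T]=0$.

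In the basis of pairings, $K$ is non-negative and irreducible, and $\mathcal T\ge1+K$ entrywise. The two matrices therefore have the same Perron--Frobenius vector $\Omega$. After normalization, $\re^{\tau K/2}\pi_0$ and $\mathcal T^k\pi_0$ both converge to $\Omega$. Since $\mathcal T=\mathcal T^*$, the same holds for the upper half of the strip. In both models, the pairings $\pi,\pi'$ induced at height $0$ by the two halves thus have a law proportional to $\Omega(\pi)\Omega(\pi')2^{\#\text{loops}(\pi,\pi')}$. These pairings determine the $\chi(n,0)$, which proves the first claim.

For the second claim, we let even translates of $S_N$ exhaust the plane. By~\eqref{eq:mixing}, in a monotone coupling of the strip with the plane, each $\chi(n,0)$ takes the same value in both with probability tending to $1$.
\end{proof}

\subsection{Connections and edges}

Theorem~\ref{th:input} concerns an edge, whereas Lemma~\ref{lem:transfer} concerns the non-local observable $\chi$. We now compare the two.

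Fix an even $n$, and consider the primal vertices $x:=(n-1,0)$, $y:=(n+1,0)$ and $o:=(n,1)$. Let $\Gamma$ be the graph formed by the eight edges incident to $x$ or $y$. For a partition $\xi$ of its six other vertices, set
\[
g(\xi):=\psi_\Gamma^\xi[x\leftrightarrow y],\qquad h(\xi):=\psi_\Gamma^\xi[\omega_{xo}+\omega_{oy}].
\]

\begin{lemma}\label{lem:local}
There is $C$ such that $Cg-h$ and $Ch-g$ are non-decreasing in $\xi$. Moreover, if $Y_n$ is the number of open edges of $\Gamma$, then for every bounded increasing function $F$,
\begin{equation}\label{eq:cov}
\Cov_\psi(\eps(n,0),F)\le C\,\Cov_\psi(Y_n,F).
\end{equation}
\end{lemma}

\begin{proof}
Both $g$ and $h$ are non-decreasing, and there are finitely many partitions. It is therefore enough to show that merging two classes of $\xi$ either changes neither of them, or increases both strictly. Contract the classes of $\xi$, and add an edge $e_*$ between the two classes to be merged. The two measures are obtained by conditioning $e_*$ to be closed or open. Recall that random-cluster measures factorize over $2$-connected components.

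Assume first that no cycle contains $e_*$ together with $xo$ or $oy$. The components containing $xo$ and $oy$ are then unaffected. Every self-avoiding path from $x$ to $y$ stays in these components, so $g$ and $h$ do not change.

Assume now that a cycle contains $e_*$ and, say, $xo$. It provides a self-avoiding path from $x$ to $o$ which uses $e_*$ and not $xo$. The event that $x\leftrightarrow o$ without using $xo$ is then strictly enlarged by the merging, so its probability increases strictly. The probability that $xo$ is open is a strictly increasing affine function of that probability. Hence $h$ increases strictly.

There is also a self-avoiding path from $x$ to $y$ through $e_*$. If the previous path avoids $y$, we append $oy$. Otherwise we split it at $y$, keep the part containing $e_*$, and add $xo$ if needed. So $g$ increases strictly too.

\medskip

To prove~\eqref{eq:cov}, we condition on the configuration $\omega'$ outside $\Gamma$:
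\[
\Cov(\eps(n,0),F)=\E\big[\Cov(\chi(n,0),F\mid\omega')\big]+\Cov\big(g(\xi),\E[F\mid\omega']\big).
\]
For fixed $\omega'$, the function $Y_n-\chi(n,0)$ is increasing. Moreover, $C\,\E[Y_n\mid\omega']-g(\xi)$ and $\E[F\mid\omega']$ are increasing in $\omega'$. We conclude by applying the FKG inequality to both terms.
\end{proof}

By duality, \eqref{eq:cov} also holds for odd $n$, where $Y_n$ counts the open primal edges around the faces $(n\pm1,0)$.

\subsection{Proof of Proposition~\ref{prop:influence}}

\emph{Upper bound.} Consider a square of $\ell\times\ell$ crossings, symmetric about the height $0$. Let $Y$ count the open edges in its two central rows. By Theorem~\ref{th:input}, for every boundary condition,
\[
|\E Y-\ell|\le C\sum_{d=1}^\ell d^{-1/2+\eta}\le C\ell^{1/2+\eta}.
\]
Let $s_\ell$ be the largest value of $\|Y-\E Y\|_*$ over boundary conditions. Lemma~\ref{lem:recursion} with $k=2$ gives $s_{2\ell}\le\sqrt2\,s_\ell+C\ell^{1/2+\eta}$, hence $s_\ell\le C\ell^{1/2+\eta}$. With $k=1$, it gives $\Var_\psi Y\le C\ell^{1+2\eta}$.

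Let $I$ be an interval of $\ell$ bonds, and set $X:=\sum_{n\in I}\eps(n,0)$. Take $Y$ for a square of side $4\ell$ whose central rows contain all the edges counted by the $Y_n$, $n\in I$. Each edge is counted at most four times, so~\eqref{eq:cov} and the FKG inequality give
\[
\Var_\psi X\le C\,\Cov_\psi(Y,X)\le C(\Var_\psi Y)^{1/2}(\Var_\psi X)^{1/2}.
\]
By Lemma~\ref{lem:transfer}, we deduce that $\phi[X^2]\le C\ell^{1+2\eta}$.

Let $B_0$ be a $4\ell$-box with $I\times\{0\}\subset B_0'$. For $\ell$ large, \eqref{eq:circuit} and the Cauchy--Schwarz inequality give
\[
\sum_{n\in I}\phi^1_{B_0}[\eps(n,0)]\le\phi[X\mid A_{B_0}]\le\left(\frac{\phi[X^2]}{\phi[A_{B_0}]}\right)^{1/2}\le C\ell^{1/2+\eta}.
\]
All terms on the left are non-negative. So there is an $n$ of each parity with $\phi^1_{B_0}[\eps(n,0)]\le C\ell^{-1/2+\eta}$. If $d\ge C\ell$, then $B$ contains an even translate of $B_0$ in which $z$ occupies one of these two positions. By monotonicity, $\phi_B^\xi[\eps(z)]\le C(1+d)^{-1/2+\eta}$. The shift by one site changes the sign of $\eps$ and exchanges wired and free conditions, which gives the opposite bound. This proves (i).

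\medskip

\emph{Lower bound.} Let $n$ be even with $2\le n\le N-4$, and let $F$ be the number of open edges at $o=(n,1)$. Let $A_1$ be the event that $o+[N,2N]\times[-2N,2N]$ has an open vertical crossing. Let $A_2,A_3,A_4$ be its images under the quarter turns around $o$. The event $A:=\bigcap_iA_i$ has probability at least $c$, and produces a circuit around $o$ within distance $CN$. Conditioning on the outermost such circuit, and using the FKG inequality inside it and~\eqref{eq:halfDelta}, we get
\[
\Cov_\psi(F,\mathbf 1_A)\ge c\,\Delta(CN).
\]
We now reduce to a single crossing, in the spirit of~\cite{DM}. The function $\sum_i\mathbf 1_{A_i}-\mathbf 1_A$ is increasing, and $A_1$ depends only on edges outside $S_N$. Hence, by symmetry,
\[
c\,\Delta(CN)\le4\Cov_\psi(F,\mathbf 1_{A_1})\le4\big(\psi^1_{S_N}[F]-\psi[F]\big).
\]
The strip is symmetric about the height $1$, so the edges $xo$ and $oy$ account for half of the last difference. Since $Cg-h$ is non-decreasing, we deduce
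\[
\psi^1_{S_N}[\chi(n,0)]-\psi[\chi(n,0)]\ge c\,\Delta(CN)\ge cN^{-1/2-\eta}.
\]
By Lemma~\ref{lem:transfer}, the left-hand side equals $\phi^1_{S_N}[\eps(n,0)]$. Any $\ell$-box lies in an even translate of $S_{\ell+8}$, within the allowed range of $n$, and wired measures decrease with the domain. This proves (ii). \qed

\section{Proofs of the Lemmas}\label{sec:lemmas}

\subsection{Proof of Lemma~\ref{lem:moments}}

By~\eqref{eq:mean} and Proposition~\ref{prop:influence}(i), every $\ell$-box satisfies
\[
|\phi_B^\xi[M(B)]|\le C\ell^{3/2+\eta}.
\]
Let $s_\ell$ now be the supremum of $\|M(B)-\phi_B^\xi[M(B)]\|_*$ over $\ell$-boxes and boundary conditions. The bars are dominated by a Poisson process of intensity $1$, so $s_2$ is finite. A $2\ell$-box splits into four $\ell$-boxes, and Lemma~\ref{lem:recursion} gives $s_{2\ell}\le2s_\ell+C\ell^{3/2+\eta}$. Hence $s_\ell\le C\ell^{3/2+\eta}$, which proves (i).

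\medskip

For (ii), let $D_1,\dots,D_K$ be the slabs from left to right, and let $\cF_k$ be generated by the bars in the first $k$ of them. Set $M_k:=M(D_k)$ and $M_{>k}:=\sum_{j>k}M_j$. The increments of the martingale $\nu[M(D)\mid\cF_k]$ are
\[
\big(M_k-\nu[M_k\mid\cF_{k-1}]\big)+\big(\nu[M_{>k}\mid\cF_k]-\nu[M_{>k}\mid\cF_{k-1}]\big).
\]
It is enough to bound their conditional norms by $C\ell^{3/2+\eta}$. For the first bracket this follows from Lemma~\ref{lem:recursion}, since $D_k$ is made of two $\ell$-boxes.

By~\eqref{eq:mean}, the second bracket is bounded by the integral over $z$ of the oscillation of $\nu[\eps(z)\mid\cF_k]$. Let $z$ be at distance $d$ to the right of $D_k$. By Proposition~\ref{prop:influence}(i), this oscillation is at most $C(1+\min\{d,\beta\})^{-1/2+\eta/2}$.

On the other hand, by (a) and (b), each piece of cylinder of length $C\beta$ contains a dual circuit winding around the time circle with probability at least $c$, whatever the configuration outside this piece. Such a circuit screens the boundary condition, as in~\eqref{eq:mixing}. So the oscillation is also at most $C\re^{-cd/\beta}$.

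We use the first bound for $d\le C\beta\log\beta$ and the second one beyond. The integral is at most $C\beta^{3/2+\eta/2}\log\beta\le C\ell^{3/2+\eta}$. \qed

\subsection{Correlations in states of low energy}

The first correction to the Heisenberg Hamiltonian contains a next-to-nearest neighbour exchange. We show that its expectation is almost the same in all states of low energy, dimerized or not.

\begin{lemma}\label{lem:stability}
There are $v_0\in\R$ and $\kappa,C>0$ with the following property. Let $0<\epsilon\le1$, and let $\langle\cdot\rangle_N$ be $SU(2)$-invariant states with $\limsup_NN^{-1}\langle H_N(0)\rangle_N\le e_0+\epsilon$. Then
\[
\limsup_{N\to\infty}\left|\frac1N\sum_n\langle\bS_{n-1}\cdot\bS_{n+1}\rangle_N-3v_0\right|\le C\epsilon^\kappa .
\]
\end{lemma}

\begin{proof}
Set $O_N:=\sum_nS^z_{n-1}S^z_{n+1}$. We claim that, for some $0<\kappa\le\frac12$ and all $|u|\le1$,
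\begin{equation}\label{eq:perturbed}
\liminf_{N\to\infty}\frac1NE_0\big(H_N(0)+uO_N\big)\ge e_0+uv_0-C|u|^{1+2\kappa}.
\end{equation}
The lemma follows from the variational principle with $u=\pm\sqrt\epsilon$, since $\langle\bS_{n-1}\cdot\bS_{n+1}\rangle_N=3\langle S^z_{n-1}S^z_{n+1}\rangle_N$.

It is enough to prove~\eqref{eq:perturbed} for small $u$. In the representation~\eqref{eq:loops}, the value of $2(-1)^nS_n^z$ is constant along each loop, and these signs are independent and uniform~\cite{AN}. Let $\zeta(n,\tau)$ be the product of the signs at the sites $n\pm1$ at time $\tau$. Since $O_N$ is diagonal, the Feynman--Kac formula reads
\[
\frac{\Tr\re^{-\beta(H_N(0)+uO_N)}}{\Tr\re^{-\beta H_N(0)}}=\E\exp\left(-\frac u4\int\zeta(z)\,dz\right).
\]
We define $4v_0$ as the $\phi$-probability that these two points lie on the same loop.

Tile the cylinder by large $\ell$-boxes, up to a bounded number of bonds, and set $r:=\ell^{1/20}$. Let $\mathcal G_z$ be the event that the loops defining $\zeta(z)$ stay within distance $r$ of $z$. By (b), $\phi[\mathcal G_z^c]\le Cr^{-c}$. Let $B^\circ$ be the set of points of $B$ at distance at least $2\sqrt\ell$ from $\partial B$, and set
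\[
Y_B:=|B\setminus B^\circ|+\int_{B^\circ}\big(\mathbf 1_{\mathcal G_z^c}-\sgn(u)\,\zeta(z)\mathbf 1_{\mathcal G_z}\big)\,dz\ \ge\ -\sgn(u)\int_B\zeta(z)\,dz .
\]
This variable is bounded by $|B|$. It depends only on the bars in $B$ and on the signs of the loops contained in $B$.

We condition on the bars outside $B$, and on the signs of the loops contained in the other boxes. The bars in $B$ then have a law $\phi_B^\xi$. The conditional mean of $\zeta(z)\mathbf 1_{\mathcal G_z}$ is the probability that $\mathcal G_z$ occurs and that the two loops coincide. This event and $\mathcal G_z$ depend only on the bars in a box $B_z$ of size $Cr$ around $z$.

In a monotone coupling of $\phi_B^\xi$ and $\phi_B^1$, any disagreement in $B_z$ increases $M(B_z)$ by at least $1$. By~\eqref{eq:mean} and Proposition~\ref{prop:influence}(i) with $\eta=1/6$, this has probability at most $Cr^2\ell^{-1/6}=C\ell^{-1/15}$. The same holds with $\phi$ in place of $\phi_B^\xi$. So the conditional mean of $Y_B$ is at most $|B|\big(-4v_0\sgn(u)+C\ell^{-c}\big)$.

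Applying Hoeffding's lemma to one box after the other, we obtain
\[
\limsup_{N\to\infty}\frac1{N\beta}\log\E\exp\left(-\frac u4\int\zeta(z)\,dz\right)\le-uv_0+C|u|\ell^{-c}+Cu^2\ell^2 .
\]
We take $\ell$ of order $|u|^{-1/3}$, use $E_0(H)\ge-\beta^{-1}\log\Tr\re^{-\beta H}$, and let $\beta\to\infty$. This gives~\eqref{eq:perturbed}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:expansion}}

We work on an open chain of $N$ sites, which does not change $e_U$. The first two steps are the usual strong coupling expansion, see~\cite{MGY,DFFR}. We only need its structure, and include the argument.

\medskip

\emph{Step 1: block diagonalization.} Write $H^{\rm Hub}=UQ+T$ with $Q:=\frac12\sum_nq_n^2$. The hopping term of the bond $n$ splits as $\sum_{j=-1}^1T_{n,j}$, where $[Q,T_{n,j}]=jT_{n,j}$. We call \emph{monomial of order $k$} a nested commutator of $k$ such operators. It vanishes unless its bonds form an interval. For a combination $Y$ of monomials, let $Y^{(j)}$ be its component satisfying $[Q,Y^{(j)}]=jY^{(j)}$.

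We look for an anti-Hermitian operator $\Sigma=\sum_{k=1}^4U^{-k}\Sigma_k$. The coefficient of $U^{1-k}$ in $\re^\Sigma H^{\rm Hub}\re^{-\Sigma}$ has the form $[\Sigma_k,Q]+Y_k$. Here $Y_k$ is a Hermitian real combination of monomials of order $k$, determined by $\Sigma_1,\dots,\Sigma_{k-1}$. We choose $\Sigma_k:=\sum_{j\neq0}Y_k^{(j)}/j$, so that this coefficient equals $Y_k^{(0)}$. In particular, $Y_2^{(0)}=[T^{(1)},T^{(-1)}]$.

Iterated commutators of a fixed order are sums of $O(N)$ bounded local terms. Since $\re^{s\Sigma}$ is unitary for real $s$, Taylor's formula gives, in operator norm,
\[
\re^\Sigma H^{\rm Hub}\re^{-\Sigma}=UQ+\sum_Iz_I+O(NU^{-4}).
\]
Here $I$ runs over the intervals of at most five sites, and $z_I$ collects the monomials of $\sum_kU^{1-k}Y_k^{(0)}$ with support $I$. Each $z_I$ is Hermitian, uniformly bounded, and commutes with $\sum_{n\in I}q_n^2$.

Let $\Pi_I$ be the projector on the states with $q_n=0$ for all $n\in I$. We have $(1-\Pi_I)z_I\ge-C\sum_{n\in I}q_n^2$, hence
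\[
UQ+\sum_Iz_I\ge(U-C)Q+\sum_I\Pi_Iz_I .
\]
On $\ker Q$, both sides reduce to the same spin Hamiltonian $H^{\rm eff}$. The right-hand side commutes with every $q_n^2$. On a sector with $k$ charged sites, it equals $(U-C)k/2+H^{\rm eff}$ with at most $Ck$ terms removed. It is therefore at least $E_0(H^{\rm eff})$ when $U$ is large. We conclude that
\[
E_0(H^{\rm Hub})=E_0(H^{\rm eff})+O(NU^{-4}).
\]

\emph{Step 2: the form of $H^{\rm eff}$.} A hop across a bond changes the parity of the number of electrons to its left. So a monomial contributes to $H^{\rm eff}$ only if each bond appears an even number of times. The orders $1$ and $3$ vanish, and the order $2$ gives $-\frac4U\sum_nt_n^2P_n$.

The terms of order $4$ act on at most three consecutive spins. They are real, symmetric and $SU(2)$-invariant, hence are combinations of $1$ and of the $\bS_i\cdot\bS_j$. Their coefficients are homogeneous quartic polynomials in the hopping amplitudes. Since $t_n^2=(W^2+\delta^2)(1+(-1)^n\rho)$, we obtain
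\[
H^{\rm eff}=\frac4U(W^2+\delta^2)\big(H_N(\rho)+uV_N\big)+O\big(U^{-3}(N\delta+1)\big),
\qquad u:=\frac{W^4}{4U^2(W^2+\delta^2)},
\]
where $V_N=\sum_n(c_0+c_1P_n+c_2\,\bS_{n-1}\cdot\bS_{n+1})$ for some universal real numbers $c_0,c_1,c_2$.

\medskip

\emph{Step 3: conclusion.} Let $\langle\cdot\rangle'$ and $\langle\cdot\rangle''$ be the states given by the normalized ground state projectors of $H_N(\rho)$ and $H_N(\rho)+uV_N$. By the variational principle,
\[
u\langle V_N\rangle''\le E_0\big(H_N(\rho)+uV_N\big)-E_0\big(H_N(\rho)\big)\le u\langle V_N\rangle' .
\]
Both states are $SU(2)$-invariant. In both, the expectation of $H_N(0)$ exceeds its minimum by at most $CN(\rho+u)$. Set $v:=c_0-c_1e_0+3c_2v_0$. By Lemma~\ref{lem:stability}, all limit points of $\langle V_N\rangle'/N$ and $\langle V_N\rangle''/N$ are within $C(\rho+u)^\kappa$ of $v$ (this is trivial unless $\rho+u$ is small). Hence
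\[
e_U(W,\delta)=\frac4U(W^2+\delta^2)f_\infty(\rho)+\frac{vW^4}{U^3}+O\left(U^{-3}(\rho+u)^\kappa+U^{-3}\delta+U^{-4}\right).
\]
As $\rho\le C\delta$ and $u\le CU^{-2}$, this proves Lemma~\ref{lem:expansion}. \qed

\end{document}
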